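\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\F{{\mathscr F}}
\def\A{{\mathscr A}}
\def\D{{\mathcal D}}
\def\B{{\mathcal B}}
\def\e{{\mathbf e}}
\def\f{{\mathbf f}}
\def\tP{\widetilde{\mathbb P}}
\def\tE{\widetilde{\mathbb E}}
\def\eps{\varepsilon}
\def\om{\omega}

\begin{document}

\title[Second order of the cover time]{The exact second order of the cover time for fractional Brownian motion in the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
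We determine the second-order term of the time that a fractional Brownian motion of index $H=1/d$ needs to come within distance $\eps$ of every point of the $d$-dimensional torus. For Brownian motion, Belius and Kistler found an iterated logarithm correction with coefficient $1$. We show that in general the coefficient is $1+\gamma_d$, where $\gamma_d$ is an explicit integral involving the correlation of adjacent increments and is strictly positive for every $d\ge3$. The correction is therefore not universal. The proof uses a decomposition into independent frequency bands in place of the Markov property.
\end{abstract}

\maketitle

\section{Introduction}

This paper shows that the frequency decomposition of a Gaussian process, which Lee and Xiao \cite{LX} use to obtain sharp oscillation laws, can also resolve the fine asymptotics of a cover time. Let $d\ge2$ and $H=1/d$. Let $X$ be a fractional Brownian motion in $\R^d$, so that its coordinates are independent and $\E(X^i(t)-X^i(s))^2=|t-s|^{2H}$. The relation $Hd=1$ defines the critical dimension, in which $X$ is neighborhood recurrent but does not hit points. We study
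\[
\mathcal C_\eps=\inf\{T>0: X([0,T]) \text{ is $\eps$-dense in } \R^d/\Z^d\}.
\]

Our main result is Theorem \ref{main}. It states that, with probability tending to one as $\eps\to0$,
\begin{equation}\label{intro}
\frac{\mathcal C_\eps}{g\log(1/\eps)}=d\log\frac1\eps-(1+\gamma_d)\log\log\frac1\eps+O\Big(\big(\log\log\tfrac1\eps\big)^{9/10}\Big),
\end{equation}
where $g=d(2\pi)^{-d/2}$ and
\begin{equation}\label{gamma}
\gamma_d=\int_0^\infty\Big[\big(1-\rho(r)^2\big)^{-d/2}-1\Big]\frac{dr}{r},
\qquad \rho(r)=\frac{(1+r)^{2H}-1-r^{2H}}{2r^H}.
\end{equation}
Here $\rho(r)$ is the correlation of the increments over adjacent intervals of lengths $1$ and $r$. Thus $\gamma_2=0$, and $\gamma_d>0$ for all $d\ge3$.

The Brownian case $d=2$ has a long history. Dembo, Peres, Rosen and Zeitouni \cite{DPRZ} found the leading term and Belius and Kistler \cite{BK} found the second. Belius, Rosen and Zeitouni \cite{BRZ} proved tightness on the sphere. Limit laws on the continuous and the discrete torus have recently been obtained in \cite{DRZ} and \cite{Z}. All of this work uses the strong Markov property, chiefly to count excursions between concentric circles. For fractional Brownian motion, Huesmann, Mattesini and Trevisan \cite{HMT} found the Wasserstein rates of equidistribution on the torus, and point to the cover time in their list of open questions. Sojourn times and polarity in the critical dimension are studied in \cite{T98,DMX,HLX}. We know of no earlier second-order result for the cover time when $H\ne1/2$.

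The formula \eqref{intro} differs from what the Brownian theory suggests. The coefficient in \cite{BK} is $1=\frac32-\frac12$, where $\frac32$ is Bramson's correction for branching Brownian motion \cite{Br} and $\frac12$ comes from the drift of a Bessel process of dimension zero. Both contributions are the same for every $d$. When $d\ge3$, the dependence between increments adds a third one of the same order.

We reveal $X$ one frequency band at a time. The conditional expectation $\ell_m(x)$ of the occupation density at $x$, given the bands up to depth $m$, is a martingale in $m$. Normalizing its noise produces an exact Brownian motion $B_m(x)$, and the motions at two points become independent soon after $e^{-m}$ falls below their distance. Proposition \ref{path} is the main step. It shows that, along the paths that decide the cover time, $u_m=\sqrt{2\ell_m/g}$ satisfies
\[
u_m\approx u_0+B_m+\frac{\gamma_d-1/2}{\sqrt{2d}}\log\frac{u_0}{u_m}.
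\]

Several of our tools come from earlier work. The use of independent frequency bands together with local nondeterminism is taken from \cite{LX} and goes back to \cite{T95,DMX}. Bands with a finite range of dependence are standard in Gaussian multiplicative chaos \cite{DRSV}. We use a corrector as in \cite{PSV}, and barrier arguments as in \cite{Br,BK}. Analogues of $\gamma_d$ occur in the large deviations of critical Galton--Watson processes, where the third moment produces a logarithmic correction \cite{NV}, and in the renormalization of a manifold interacting with a point \cite{DDG}.

Section 2 sets up the decomposition, and Section 3 identifies the constants. The expansion of $u_m$ is proved in Section 4. In Section 5 we find points where $\ell_m$ is small, and in Section 6 we prove \eqref{intro}. Throughout, $c$ and $C$ are positive finite constants that may change from line to line.

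\section{The frequency decomposition}

Fix an even function $\psi\ge0$ in $C_c^\infty(-\frac12,\frac12)$ and put $k=\psi*\psi$. We normalize $\psi$ so that $2\int_\R e^{-2r}(k(0)-k(e^{dr}))\,dr=1$. Let $v=k(0)/2$ and let $p$ be the density of $N(0,vI_d)$. Let $W$ be an $\R^d$-valued white noise on $\R^2$. For $0\le m\le\infty$, define $X_m=X_0+Y_m$, where
\begin{align*}
X_0(t)&=\int_{-\infty}^0\int_\R e^{-r}\big[\psi(e^{dr}t-y)-\psi(y)\big]W(dr,dy),\\
Y_m(t)&=\int_0^m\int_\R e^{-r}\psi(e^{dr}t-y)\,W(dr,dy).
\end{align*}
By scaling, $X_\infty-X_\infty(0)$ is a fractional Brownian motion. Translations do not affect $\mathcal C_\eps$, so we take $X=X_\infty$.

Let $\F_m$ be generated by $W$ on $(-\infty,m]\times\R$, and write $\E_m$ and $\P_m$ for conditioning on $\F_m$. For $m<\infty$ the curve $X_m$ is smooth. The process $X-X_m$ is stationary and independent of $\F_m$, its coordinates have variance $ve^{-2m}$, and its values at times at least $e^{-dm}$ apart are independent.

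We will need to restart the construction, so we work in the following setting unless stated otherwise.

\begin{assumption}\label{ass}
The curve $X_0$ is deterministic and of class $C^1$, the time horizon is $T\ge1$, and the torus is $\R^d/\mathbb L$ with $\mathbb L=q\Z^d$, $q\ge1$. We also allow $\mathbb L=\{0\}$.
\end{assumption}

Constants never depend on $X_0$, $T$ or $\mathbb L$. Conditionally on $\F_m$, the process $e^m(X(e^{-dm}\,\cdot)-x)$ is again of this form, with horizon $e^{dm}T$ and lattice $e^m\mathbb L$. This remains true when $m$ is an integer stopping time and $x$ is $\F_m$-measurable. We call it \emph{restarting at} $(m,x)$.

Equip $\mathcal E=C^1([-2,2];\R^d)$ with the norm $\|\om\|=\sup|\om|+\sup|\om'|$. Fix $x\in\R^d$. For $z\in\mathbb L$, define $\om_{m,z,t}\in\mathcal E$ by
\[
\om_{m,z,t}(\tau)=e^m\big(X_m(e^{-dm}(t+\tau))-x-z\big).
\]
For a function $\phi$ on $\mathcal E$, write $(p\phi)(\om)=p(\om(0))\phi(\om)$ and set
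\[
\Phi_m[\phi]=\sum_{z\in\mathbb L}\int_0^{e^{dm}T}(p\phi)(\om_{m,z,t})\,dt,
\qquad \ell_m(x)=\Phi_m[1],\qquad \Lambda_m(x)=\Phi_m\big[e^{\|\om\|^{3/2}}\big].
\]
Then $\ell_m$ is the density of the conditional expectation, given $\F_m$, of the occupation measure on the torus. The quantity $\Lambda_m$ controls the speed of $X_m$ near $x$.

\begin{lemma}\label{semi}
If $\phi$ is nonnegative or of polynomial growth, then $\E_m\Phi_{m+s}[\phi]=\Phi_m[P_s\phi]$, where $P_s\phi(\om)=\E\,\phi(S_s\om+\zeta_s)$ is a semigroup. The maps $S_s$ are linear, the $\zeta_s$ are centered Gaussian elements of $\mathcal E$, and
\[
\|S_s\|\le Ce^{-s},\qquad (S_s\om)(0)=e^{-s}\om(0),\qquad \sup_s\E\, e^{c\|\zeta_s\|^2}<\infty .
\]
If $\phi$ depends only on $\om|_{[-1,1]}$, then so does $P_s\phi$.
\end{lemma}

\begin{proof}
Given $\om_{m,z,t}=\om$, the function $\om_{m+s,z,e^{ds}t}$ has the law of $\hat\om=e^s(\om+Y_s)(e^{-ds}\,\cdot)$. Let $\xi$ be independent with density $p$. Then $Z=Y_s(0)+e^{-s}\xi$ also has density $p$, and $e^{ds}p(\hat\om(0))$ is the conditional density of $Z$ at $-\om(0)$ given $Y_s$. Hence
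\[
e^{ds}\,\E(p\phi)(\hat\om)=p(\om(0))\,\E[\phi(\hat\om)\mid Z=-\om(0)]=:p(\om(0))P_s\phi(\om).
\]
This proves the identity, and the tower property shows that $P_s$ is a semigroup.

Let $c_s(\tau)=\int_0^se^{-2r}k(e^{dr}\tau)\,dr$ be the covariance function of a coordinate of $Y_s$. Regression on $Z$ gives
\[
S_s\om=e^s\big(\om-v^{-1}c_s\,\om(0)\big)(e^{-ds}\,\cdot),\qquad
\zeta_s=e^s\big(Y_s-v^{-1}c_sZ\big)(e^{-ds}\,\cdot).
\]
The last assertion is clear from these formulas. We have $c_s(0)=v(1-e^{-2s})$, and $|k'(\tau)|\le C|\tau|$ implies $|c_s'(e^{-ds}\tau)|\le Ce^{(d-2)s}$ for $|\tau|\le2$. As $d\ge2$, the claims about $S_s$ follow. The coordinates of $\zeta_s(0)$ have variance at most $v$. For $j=1,2$, those of $\zeta_s^{(j)}(\tau)$ have variance at most $C\int_0^se^{(2dj-2)(r-s)}dr\le C$. The inequalities of Sobolev and Fernique complete the proof.
\end{proof}

Lemma \ref{semi} gives $P_s[e^{\|\cdot\|^{3/2}}](\om)\le C\exp(\eta_s\|\om\|^{3/2})$ with $\eta_s=Ce^{-s}$. Fix an integer $s_0$ with $\eta_{s_0}\le1/4$. For $s\ge s_0$, H\"older's inequality and the bound $p(y-x)\le p(y)e^{C|x||y|}$ yield, respectively,
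\begin{align}
\E_m\Lambda_{m+s}(x)&\le C(1+\ell_m(x))\,\Lambda_m(x)^{\eta_s},\label{lyap1}\\
\ell_0(x)+\E\Lambda_s(x)&\le C\Lambda_0(0)\qquad\text{for }x\in[0,1]^d.\label{lyap2}
\end{align}

Let $w(\om)=(1+|\om(0)|)\log(e+\|\om\|)$. Denote by $\A$ the class of smooth functions $\phi$ on $\mathcal E$ such that $\phi$ and each Fr\'echet derivative $D^j\phi$ are bounded by a multiple of a power of $w$. Note that $w(S_s\om+\zeta)\le Cw(\om)w(\zeta)$. For $\phi\in\A$ and $j\ge1$ we therefore have $|P_s\phi|\le Cw^C$ and $\|D^jP_s\phi\|\le Ce^{-s}w^C$. It follows that
\[
|P_{s+s'}\phi(0)-P_s\phi(0)|=|\E P_s\phi(\zeta_{s'})-P_s\phi(0)|\le Ce^{-s}.
\]
So $\bar\phi=\lim_{s\to\infty}P_s\phi(0)$ exists, and by the mean value theorem,
\begin{equation}\label{mix}
|P_s\phi(\om)-\bar\phi|+\|DP_s\phi(\om)\|\le Cw(\om)^C\min\{1,e^{-s}(1+\|\om\|)\}.
\end{equation}
If $\bar\phi=0$, we call $\phi$ \emph{centered}. In that case $\int_0^\infty P_s\phi\,ds$ is also a centered element of $\A$.

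Let $b^1,\dots,b^d$ be the standard basis of $\R^d$. Define $\D_r[\phi]\in L^2(\R;\R^d)$ by
\[
\D_r[\phi]^i(y)=\sum_z\int_0^{e^{dr}T}D(p\phi)(\om_{r,z,t})\big[\psi(t+\cdot-y)b^i\big]\,dt .
\]
If $\phi\in\A$ depends only on $\om|_{[-1,1]}$, define $\B\phi\in\A$ by
\[
\B\phi(\om)=\frac1{p(\om(0))}\int_{-2}^2D(p\phi)(\om)\big[k(\cdot-\tau)\nabla p(\om(\tau))\big]\,d\tau .
\]
We abbreviate $\iint F_r(y)\cdot W(dr,dy)$ to $\int F_r\,dW$.

\begin{lemma}\label{brack}
For $\phi\in\A$, $m'\le m$ and any $j\ge0$,
\begin{align}
\Phi_m[\phi]&=\Phi_{m'}[P_{m-m'}\phi]+\int_{m'}^m\D_r[P_{m-r}\phi]\,dW,\label{rep}\\
\|\D_r[\phi]\|_2^2&\le C_j\,\Phi_r\big[(|\phi|+\|D\phi\|)^2(1+|\om(0)|)^{-j}\big],\label{Dbd}
\end{align}
where $C_j$ does not depend on $\phi$. In particular, $\|\D_r[1]\|_2^2\le C\ell_r$. If $\phi$ depends only on $\om|_{[-1,1]}$, then
\begin{equation}\label{cross}
\big|\langle\D_r[\phi],\D_r[1]\rangle-\Phi_r[\B\phi]\big|\le Ce^{-r}\Phi_r[(1+\|\om\|)^C]+\partial_r .
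\end{equation}
Here $\partial_r$ is the part of $C\Phi_r[w^C]$ that comes from $t$ within distance $2$ of $\{0,e^{dr}T\}$. The first term on the right is absent when $\mathbb L=\{0\}$.
\end{lemma}

\begin{proof}
The noise $W^i(dr,dy)$ moves $\om_{r,z,t}$ in the direction $\psi(t+\cdot-y)b^i$. So \eqref{rep} is the Clark--Ocone formula combined with Lemma \ref{semi}.

In the definition of $\D_r[\phi](y)$, the integrand vanishes for $|t-y|>3$ and is bounded by $Cp(\om(0))(1+|\om(0)|)(|\phi|+\|D\phi\|)$. Also, $\sum_zp(\om_{r,z,t}(0))(1+|\om_{r,z,t}(0)|)^{j+2}\le C_j$. The Cauchy--Schwarz inequality gives \eqref{Dbd}.

Integration in $y$ shows that the inner product in \eqref{cross} equals
\[
\sum_{z,z'}\iint_{[0,e^{dr}T]^2}D(p\phi)(\om_{r,z,t})\big[k(\cdot+t-t')\nabla p(\om_{r,z',t'}(0))\big]\,dt'\,dt .
\]
Only $|t-t'|\le2$ contributes. The terms with $z'=z$ give $\Phi_r[\B\phi]$, up to an error $\partial_r$. For the other terms, use $\sum_{z\in\mathbb L\setminus\{0\}}|\nabla p(y+e^rz)|\le Ce^{-r}(1+|y|)$.
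\end{proof}

The next lemma relates $\ell$ and $\Lambda$ to covering.

\begin{lemma}\label{hit}
\begin{enumerate}
\item[(i)] For $m\ge1$, $\P_m\{\operatorname{dist}(x,X([0,T])+\mathbb L)>e^{-m}\}\le e^{-c\ell_m(x)}$.
\item[(ii)] There is a function $\kappa$, not depending on $X_0,T,\mathbb L$, with $\kappa(0+)=0$ and
\[
\E\big|\{y:|y|\le1,\ \operatorname{dist}(y,X([0,T])+\mathbb L)\le\delta\}\big|\le\kappa(\delta)\Lambda_0(0),\qquad 0<\delta\le1 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By symmetry, $\int_{|y'|\le1}p(y+y')\,dy'\ge cp(y)$. Hence $X(e^{-dm}t)$ lies within $e^{-m}$ of $x+\mathbb L$ with conditional probability at least $c\sum_zp(\om_{m,z,t}(0))$. These events are conditionally independent as $t$ ranges over a translate of $\Z$. For some translate, the sum of their probabilities over $t\in[0,e^{dm}T]$ is at least $c\ell_m(x)$.

(ii) The coordinates of $Y=Y_\infty$ have spectral density
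\[
c\int_0^\infty e^{-(2+d)r}|\hat\psi(e^{-dr}\xi)|^2dr\ge c(1+|\xi|)^{-2}.
\]
So, on an interval of length at most $1$, the Cameron--Martin norm of $Y$ is dominated by the $C^1$ norm. The range of fractional Brownian motion has Lebesgue measure zero a.s.\ when $Hd=1$ (see \cite{T98}, or \cite{HLX}). Since fractional Brownian motion is, up to translation, $Y$ plus an independent smooth curve, it follows that $|Y([0,1])|=0$ a.s.

Partition $[0,T]$ into intervals $I$ with lengths in $[\frac12,1]$. Fix $I$ and $z$, and put $h=X_0-z$, $K=\sup_I|h|+\sup_I|h'|$ and $y_0=\min_I|h|$. Let $V$ be the expected volume of the part of the unit ball within $\delta$ of $(h+Y)(I)$. Let $\Lambda'$ be the contribution of $(I,z)$ to $\Lambda_0(0)$. It suffices to show that $V/\Lambda'\to0$ uniformly as $\delta\to0$.

By the Borell--TIS inequality, $V\le C\P\{\sup_I|Y|\ge y_0-2\}\le Ce^{-y_0^2/(2v)+CK}$. Also, $|h|\le y_0+1$ on a subinterval of length $c/(1+K)$, so $\Lambda'\ge c\exp(-y_0^2/(2v)-CK+K^{3/2})$. Thus $V/\Lambda'$ is small whenever $K$ is large. When $K$ is bounded, $\Lambda'$ is bounded below, and $V\to0$ uniformly by the Cameron--Martin formula, the Cauchy--Schwarz inequality and $|Y([0,1])|=0$.
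\end{proof}

\section{Identification of the constants}

The function $\B1$ depends only on $\om|_{[-1,1]}$, so we may define
\[
g=\tfrac12\overline{\B1},\qquad \chi=\tfrac12\B1-g,\qquad \Gamma=\int_0^\infty P_s\chi\,ds,\qquad \beta=\overline{\B\Gamma}.
\]
Since $P_s\Gamma+\int_0^sP_{s'}\chi\,ds'=\Gamma$, formula \eqref{rep} gives
\begin{equation}\label{sde}
d\ell_r=\D_r[1]\,dW,\qquad d\Phi_r[\Gamma]=-\Phi_r[\chi]\,dr+\D_r[\Gamma]\,dW .
\end{equation}

\begin{proposition}\label{const}
The integral \eqref{gamma} is finite, $g=d(2\pi)^{-d/2}$, and $\beta=g^2\gamma_d/d$.
\end{proposition}

\begin{proof}
Take $T=1$, $\mathbb L=\{0\}$ and the original random curve $X_0$. Write $\mathbf E=\int_{\R^d}dx\,\E$ and $M_j(m)=\mathbf E\,\ell_m^j$. We evaluate $M_2$ and $M_3$ in two ways.

Let $\xi$ be independent of $X_0$ with density $p$. By Lemma \ref{semi}, for a Borel set $J\subset[0,1]$, the times $t\in e^{dm}J$ contribute $|J|\,\E P_m\phi(\xi+X_0-X_0(0))$ to $\mathbf E\Phi_m[\phi]$. Hence $\mathbf E\Phi_m[\phi]=\bar\phi+O(e^{-m})$ for $\phi\in\A$, and $\mathbf E(\partial_m+\partial_m^2)=O(e^{-dm})$. By \eqref{mix}--\eqref{Dbd}, we also have $\mathbf E\,\Phi_m[\Gamma]^2=O(1)$.

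It\^o's formula, \eqref{sde} and \eqref{cross} give $M_2'=2g+O(e^{-m})$. Thus $M_2=2gm+c_0+O(e^{-m})$ for some $c_0\in\R$. In the same way,
\begin{align*}
M_3'&=6gM_2+6\,\mathbf E(\ell_m\Phi_m[\chi])+O\big(\mathbf E(\ell_m\partial_m)\big),\\
\tfrac{d}{dm}\mathbf E(\ell_m\Phi_m[\Gamma])&=-\mathbf E(\ell_m\Phi_m[\chi])+\beta+O(e^{-m}).
\end{align*}
By the Cauchy--Schwarz inequality, $\mathbf E(\ell_m\partial_m)$ is integrable in $m$ and $\mathbf E(\ell_m\Phi_m[\Gamma])=O(\sqrt m)$. Integrating, we obtain
\begin{equation}\label{M1}
M_2=2gm+O(1),\qquad M_3-\tfrac32M_2^2=6\beta m+O(\sqrt m).
\end{equation}

Now we compute directly. Let $t_1<t_2<t_3$ in $[0,1]$ have gaps $s$ and $s'$. Put $Z_i=X_m(t_i)+e^{-m}\xi_i$, where the $\xi_i$ are independent copies of $\xi$. The coordinates of $Z_2-Z_1$ have variance
\[
\sigma^2(s)=s^{2H}+2\int_m^\infty e^{-2r}k(e^{dr}s)\,dr .
\]
With $\delta=e^{-dm}$, we have $\sigma(s)\asymp(s\vee\delta)^H$ for all $s$, and $\sigma(s)^d=s$ for $s\ge\delta$. Let $\rho_m$ be the correlation between corresponding coordinates of $Z_2-Z_1$ and $Z_3-Z_2$. Integration in $x$ produces the density of these differences at the origin, so
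\begin{align*}
M_2&=2(2\pi)^{-d/2}\int_0^1\frac{1-s}{\sigma(s)^d}\,ds=2(2\pi)^{-d/2}\log(1/\delta)+O(1),\\
M_3&=6(2\pi)^{-d}\int_0^1\!\!\int_0^1\frac{(1-s-s')_+}{\sigma(s)^d\sigma(s')^d}\,(1-\rho_m^2)^{-d/2}\,ds\,ds' .
\end{align*}
The first line identifies $g$.

To bound $\rho_m$, assume by symmetry that $s\le s'$. Consider $e^{-m}\xi_3$ together with the bands of $X_m(t_3)$ whose range $e^{-dr}$ is at most $s'$. Their sum has coordinate variance $v(s'\vee\delta)^{2H}$, and it is independent of $Z_1$, $Z_2$ and the rest of $Z_3$. This local nondeterminism gives $1-\rho_m^2\ge c$. Moreover,
\[
|\rho_m|=\frac{|\sigma^2(s+s')-\sigma^2(s)-\sigma^2(s')|}{2\sigma(s)\sigma(s')}\le C\Big(\frac{s\vee\delta}{s'\vee\delta}\Big)^H .
\]
This is trivial for $s'\le\delta$, and otherwise follows from $(s+s')^{2H}-s'^{2H}\le s^{2H}$. For $s,s'\ge\delta$ we have $\rho_m=\rho(s/s')$. Hence $F=(1-\rho^2)^{-d/2}-1$ satisfies $F(r)\le C\min(r,1/r)^{2H}$, and $\gamma_d<\infty$.

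Since $0\le(1-s)(1-s')-(1-s-s')_+\le ss'$, replacing $(1-\rho_m^2)^{-d/2}$ by $1$ in $M_3$ gives $\frac32M_2^2+O(1)$. By the bounds on $\rho_m$, the region $s\wedge s'\le\delta$ contributes $O(1)$ to the remainder. Therefore
\[
M_3-\tfrac32M_2^2=\frac6{(2\pi)^d}\iint_{s,s'\ge\delta}(1-s-s')_+F\Big(\frac s{s'}\Big)\frac{ds\,ds'}{ss'}+O(1)=\frac{6\gamma_d}{(2\pi)^d}\log\frac1\delta+O(1).
\]
Comparison with \eqref{M1} gives $\beta=d(2\pi)^{-d}\gamma_d=g^2\gamma_d/d$.
\end{proof}

\section{A pathwise expansion}

From now on $n$ is a large integer, and
\[
a=\sqrt{2d},\qquad u_m=u_m(x)=\sqrt{2\ell_m(x)/g},\qquad \lambda_0=(\log n)^{25/24}.
\]
Fix $x\in[0,1]^d$ and $R\in(0,\infty]$. Let $\D_r^R$ be obtained from $\D_r[1]$ by keeping only those $(z,t)$ for which $\|\om_{r,z,t}\|\le R$. Put $\e_r=\D^R_r/\|\D^R_r\|_2$. If $\D_r^R=0$, let $\e_r$ instead be a fixed unit vector supported in $(-\infty,-3)$. When finitely many points $x$ are considered together, we choose these fixed vectors orthogonal to each other.

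By L\'evy's theorem, $B_m=B_m(x)=\int_0^m\e_r\,dW$ is a standard Brownian motion. Define $\tP=e^{-aB_n-dn}\,\P$ on $\F_n$. Under $\tP$, $d\widetilde W=dW+a\e_r\,dr$ is a white noise and $\widetilde B_m=B_m+am$ is a Brownian motion.

\begin{proposition}\label{path}
Suppose that $\Lambda_0(0)\le n^3$, $\lambda\ge\lambda_0$ and $R\ge\lambda^2$. Put $L=\lambda^{4/5}$. If $n$ exceeds a constant, then there is an event $G_\lambda\in\F_n$ with $\tP(G_\lambda^c)\le e^{-\lambda}$ on which the following hold.
\begin{enumerate}
\item[(i)] For $0\le r\le m\le n$, we have $u_m\le C(n^2+\lambda)$ and
\[
|B_m-B_r|+|u_m-u_r|\le C(m-r)+C\sqrt{\lambda(m-r+1)}.
\]
\item[(ii)] $\Lambda_j+\int_{j-1}^j\Lambda_r\,dr\le e^{\lambda^2}$ for all integers $s_0<j\le n$.
\item[(iii)] If $m\le n$ and $u\ge L$ on $[0,m]$, then
\[
\Big|u_m-u_0-B_m-\frac{\gamma_d-1/2}{a}\log\frac{u_0}{u_m}\Big|\le L .
\]
\end{enumerate}
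\end{proposition}

\begin{proof}
Call an event \emph{likely} if its complement has $\tP$-probability at most $Ce^{-2\lambda}$. The event $G_\lambda$ will be the intersection of a bounded number of likely events. Write $O_*(y)$ for a quantity bounded in absolute value by $C(\log\lambda)^Cy$. We will often use that $\log n=o(\lambda)$.

Let $N$ be a continuous local $\tP$-martingale starting from $0$. Apply the exponential martingale inequality at each dyadic level of $\langle N\rangle$. This shows that, outside an event of probability $e^{-10\lambda}$,
\begin{equation}\label{self}
|N_r|\le C\sqrt{\lambda(1+\langle N\rangle_r)}\quad\text{whenever }\langle N\rangle_r\le e^\lambda .
\end{equation}

\emph{Step 1: proof of} (i). Since $\|\D_r[1]\|_2\le Cu_r$, the processes $B$ and $\sqrt{1+u^2}$ have bounded drift and diffusion coefficients under $\tP$. Apply \eqref{self} to their martingale parts, started from each integer time. As $u_0\le Cn^{3/2}$ by \eqref{lyap2}, we see that (i) is likely.

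\emph{Step 2: proof of} (ii). Let $\Lambda_j^*$ be the left side of (ii). For $i<j$, the Cauchy--Schwarz and Markov inequalities give
\begin{equation}\label{CS}
\tP(\Lambda_j^*>e^y\mid\F_i)\le e^{d(j-i)}\big(e^{-y}\,\E_i\Lambda_j^*\big)^{1/2}.
\end{equation}
Take $i=0$ and use \eqref{lyap2}. It is then likely that (ii) holds for $j\le2\lambda$, and that $\log\Lambda_j^*\le(n+\lambda)^2$ for all $s_0<j\le n$. For $j>2\lambda$, take $i=j-\lceil\lambda\rceil$. On the $\F_i$-event where $\log\Lambda_i\le(n+\lambda)^2$ and $u_i\le C(n^2+\lambda)$, the bound \eqref{lyap1} gives $\E_i\Lambda_j^*\le C(n^2+\lambda)^2$. Now \eqref{CS} with $y=\lambda^2$ shows that (ii) is likely.

Put $b_r=e^{-\lambda^3/2}\Lambda_r$. For any fixed $\phi$ of polynomial growth, the part of $\Phi_r[|\phi|]$ coming from $\|\om\|>\lambda^2$ is at most $b_r$. By (ii), both $\int_{s_0}^nb_r\,dr$ and each $b_j$, $s_0<j\le n$, are at most $e^{-\lambda^2}$.

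\emph{Step 3: concentration of centered functionals.} Set
\[
m_0=\lceil\log^2\lambda\rceil,\qquad s_1=s_0+1,\qquad\theta_r=\sqrt\lambda/u_r+e^{-r/4}.
\]
Let $\phi$ be one of the centered functions $\chi$, $\Gamma$, $\B\Gamma-\beta$. Fix $m\in[m_0,n]$ and apply \eqref{rep} with $m'=s_1$. By \eqref{mix} and \eqref{Dbd},
\[
\|\D_r[P_{m-r}\phi]\|_2=O_*\big(\min\{1,\lambda^2e^{-(m-r)}\}u_r+\sqrt{b_r}\big).
\]
Suppose that (i) and (ii) hold and $u_m\ge L$. Then $u_r\le Cu_m(1+m-r)$ for $r\le m$. Hence the stochastic integral in \eqref{rep} has bracket $O_*(u_m^2)$, and its drift under $\tP$ is $O_*(u_m)$. By \eqref{mix}, the initial term is at most $C\lambda^Ce^{-m}u_{s_1}^2+1\le e^{-m/2}u_m^2+1$ in absolute value. So, unless \eqref{self} fails for the martingale part at time $m$,
\begin{equation}\label{conc}
\Phi_m[\phi]=O_*(\theta_mu_m^2).
\end{equation}
Let $\mathcal N$ be the set of $m\in[m_0,n]$ at which $b_m>1$, or at which \eqref{self} fails for one of the three functions. By a union bound and Fubini's theorem, it is likely that $\mathcal N$ contains no integer and that $|\mathcal N|\le e^{-\lambda}$.

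\emph{Step 4: the equation for $u$.} Let $\tau=n\wedge\inf\{r:u_r<L\}$. By (i), time intervals of length $m_0$ change the expression in (iii) by $O_*(\sqrt\lambda)$. So it suffices to estimate its increment over $[m_0,m]$ for integers $m\in[m_0,\tau]$. All martingales below start at $m_0$ and are stopped at $\tau$.

Put $\f_r=\D_r[1]/(gu_r)$ and $\varsigma_r=\|\f_r\|_2\le C$. It\^o's formula gives
\begin{equation}\label{du}
du_r=\f_r\,d\widetilde W-\Big(a\langle\f_r,\e_r\rangle+\frac{\varsigma_r^2}{2u_r}\Big)dr .
\end{equation}
By \eqref{Dbd}, we have $\|\D_r[\Gamma]\|_2^2=O_*(u_r^2+b_r)$ for all $r$.

Let $r\in[m_0,\tau]\setminus\mathcal N$. Then $\theta_r\le2\lambda^{-3/10}$, and the right side of \eqref{cross} is $O_*(\theta_r^2u_r^2)$. Together with \eqref{conc}, this yields
\[
\varsigma_r^2=1+\frac{2\Phi_r[\chi]}{g^2u_r^2}+O_*(\theta_r^2)=1+O_*(\theta_r),\qquad
\langle\D_r[\Gamma],\D_r[1]\rangle=\beta\ell_r+O_*(\theta_ru_r^2).
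\]
The proof of \eqref{Dbd} shows that $\|\D_r^R-\D_r[1]\|_2^2\le Cb_r\le C$. Hence the unit vectors $\e_r$ and $\f_r/\varsigma_r$ are within $C/u_r$ of each other, and their inner product is $1-O(u_r^{-2})$. We conclude that
\begin{equation}\label{coef}
\begin{gathered}
\|\f_r-\e_r\|_2=O_*(\theta_r),\qquad
\langle\f_r,\e_r\rangle=1+\frac{\Phi_r[\chi]}{g^2u_r^2}+O_*(\theta_r^2),\\
\langle\D_r[\Gamma],\e_r\rangle=\tfrac12\beta u_r+O_*(\theta_ru_r).
\end{gathered}
\end{equation}
On $\mathcal N$, every $dr$-integrand below is at most $(n+\lambda)^C(1+b_r)$. So $\mathcal N$ contributes at most $e^{-\lambda/2}$ to each integral, and we absorb this in the error terms.

Let $J=\int_{m_0}^mu_r^{-2}dr$. Off $\mathcal N$, the drift of $1/u_r$ is at least $\frac a2u_r^{-2}$. Its martingale part $N$ satisfies $\langle N\rangle_m\le CJ/L^2$. For any fixed $c>0$, the exponential martingale inequality makes it likely that $-N\le cL^2\langle N\rangle+C\lambda/L^2$ at all times. Taking $c$ small and using $1/u_m\le1/L$, we get
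\begin{equation}\label{J}
J\le C\lambda^{-3/5},\qquad \int_{m_0}^m\theta_r^2\,dr\le C\lambda^{2/5}.
\end{equation}
By \eqref{self}, we may assume that each martingale below, whose bracket is $O_*(\lambda^{2/5})$, is itself $O_*(\lambda^{7/10})$. Applying \eqref{du} and \eqref{coef} to $u-B$ and to $\log u$ now gives
\begin{align}
\big[u-B\big]_{m_0}^m&=-\frac a{g^2}\int_{m_0}^m\frac{\Phi_r[\chi]}{u_r^2}\,dr-\frac12\int_{m_0}^m\frac{dr}{u_r}+O_*(\lambda^{7/10}),\label{e1}\\
\log\frac{u_{m_0}}{u_m}&=a\int_{m_0}^m\frac{dr}{u_r}+O_*(\lambda^{7/10}).\label{e2}
\end{align}

\emph{Step 5: the corrector.} By (i), for $r\in[j,j+1]\subset[m_0,m]$ we have $|u_r^{-2}-u_j^{-2}|\le C\theta_ru_r^{-2}$ and $\theta_j\asymp\theta_r$. By \eqref{conc} and \eqref{J}, replacing $u_r^{-2}$ with $u_{\lfloor r\rfloor}^{-2}$ in the first integral of \eqref{e1} costs $O_*(\lambda^{2/5})$. By \eqref{sde}, the new integral equals
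\[
-\sum_{j=m_0}^{m-1}\frac{\Phi_{j+1}[\Gamma]-\Phi_j[\Gamma]}{u_j^2}
+\int_{m_0}^m\frac{\D_r[\Gamma]}{u_{\lfloor r\rfloor}^2}\,d\widetilde W
-a\int_{m_0}^m\frac{\langle\D_r[\Gamma],\e_r\rangle}{u_{\lfloor r\rfloor}^2}\,dr .
\]
Summation by parts and \eqref{conc} show that the sum is $O_*(1+\sum_j\theta_j^2)=O_*(\lambda^{2/5})$. The martingale has bracket $O_*(1)$. The last term is evaluated by \eqref{coef}. Hence
\[
\int_{m_0}^m\frac{\Phi_r[\chi]}{u_r^2}\,dr=-\frac{a\beta}2\int_{m_0}^m\frac{dr}{u_r}+O_*(\lambda^{7/10}).
\]
By Proposition \ref{const}, $a^2\beta/(2g^2)=\gamma_d$. Substituting into \eqref{e1} and using \eqref{e2}, we obtain (iii), because $O_*(\lambda^{7/10})\le L$ when $n$ is large.
\end{proof}

\section{Points of small occupation}

Put
\[
U_n=an-\frac{1+\gamma_d}a\log n,\qquad L_0=\lambda_0^{4/5}=(\log n)^{5/6}.
\]
We will use the following consequence of the reflection principle. The transition density of Brownian motion killed at $0$, from $y>0$ to $y'>0$ in time $t$, is at most $Cyy't^{-3/2}$. It is at least $cyy't^{-3/2}$ when $y,y'\le1\le t$.

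\begin{lemma}\label{descent}
Suppose that $n$ is large, $\Lambda_0(0)\le n^3$, and $u_0\le U_n-(\log n)^{9/10}$ on $[0,1]^d$. Then there are an integer stopping time $m\le n+\lceil L_0\rceil$ and an $\F_m$-measurable point $x$ such that
\[
\P\{\Lambda_m(x)\le(\log n)^{7/4}\}\ge1-C(\log n)^{-1/12}.
\]
\end{lemma}

\begin{proof}
Take $R=\lambda_0^2$ and let $x$ range over the grid $e^{-n}\Z^d\cap[0,\frac12]^d$. Suppose that $\D_r^R(x)$ and $\D_r^R(x')$ are both nonzero at some $y$. Then, at some time, $X_r$ is within $Re^{-r}$ of both $x+\mathbb L$ and $x'+\mathbb L$. Hence $\langle\e_r(x),\e_r(x')\rangle=0$ as soon as $e^r|x-x'|>2R$. By L\'evy's theorem, from that time on the increments of $B(x)$ and $B(x')$ are independent of each other and of the past.

Let $r_0=\lceil\sqrt{\log n}\rceil$, $N=n-r_0$ and $\alpha=a-\frac{3\log N}{2aN}$. Define
\[
Z_s=1+B_{r_0+s}(x)-B_{r_0}(x)+\alpha s,\qquad A(x)=\{Z>0\text{ on }[0,N],\ Z_N\le1\},
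\]
and put $\pi_s(x)=\P_{r_0+s}(A(x))$. Removing the drift by Girsanov's theorem, we find that $\P(A(x))\asymp e^{-\alpha^2N/2}N^{-3/2}$ and
\[
\pi_s(x)\le C\mathbf 1_{\{Z>0\text{ on }[0,s]\}}(1+Z_s)\,e^{-\alpha Z_s-\alpha^2(N-s)/2}(N-s+1)^{-3/2}.
\]
Removing the drift once more gives
\begin{equation}\label{ratio}
\frac{\E\,\pi_s(x)^2}{\P(A(x))^2}\le\frac{Ce^{\alpha^2s/2}N^3}{(N-s+1)^3(s+1)^{3/2}}\le\frac{Ce^{ds}}{(1+\min\{s,N-s\})^{3/2}}.
\end{equation}
In the last step we used $e^{\alpha^2s/2}\le Ce^{ds}N^{-3s/(2N)}$ and $N^{(N-s)/N}\le N-s+1$.

For a pair of grid points, let $s$ be the least integer in $[0,N]$ with $e^{r_0+s}|x-x'|>2R$, or $s=N$ if there is none. If $s=0$, then $A(x)$ and $A(x')$ are independent. In general,
\[
\P(A(x)\cap A(x'))=\E[\pi_s(x)\pi_s(x')]\le\E\,\pi_s(x)^2 ,
\]
since $\pi_s(x)$ and $\pi_s(x')$ have the same law. A given value $s\ge1$ occurs for a proportion at most $CR^de^{-d(r_0+s)}$ of the pairs. By \eqref{ratio} and Chebyshev's inequality, some $A(x)$ occurs with probability at least $1-CR^de^{-dr_0}$.

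On $A(x)$ we have $B_n\le\widetilde B_{r_0}-an+\frac3{2a}\log n$. Let $G(x)$ be the event $G_{\lambda_0}$ for the point $x$. Then
\[
\P(A(x)\setminus G(x))\le e^{-dn}n^{3/2}\,\tE\big[e^{a\widetilde B_{r_0}};G(x)^c\big]\le e^{-dn}n^2e^{-\lambda_0/2}.
\]
So, with probability at least $1-1/\log n$, both $A(x)$ and $G(x)$ occur at some grid point. At such a point, Proposition \ref{path}(i) gives $B_n\le-an+\frac3{2a}\log n+L_0$.

Let $\varphi(u)=u+a^{-1}(\gamma_d-\frac12)\log u$, which is positive and increasing on $[L_0,\infty)$. If we had $u\ge L_0$ on $[0,n]$, then Proposition \ref{path}(iii) would give
\[
0<\varphi(u_n)\le\varphi(u_0)+B_n+L_0\le-(\log n)^{9/10}+2L_0+C,
\]
which is false for large $n$. By parts (i) and (ii), there is therefore an integer $j\le n$ with $u_j(x)\le2L_0$ and $\Lambda_j(x)\le e^{\lambda_0^2}$.

Let $j$ be the first integer at which some grid point has these two properties, and let $x$ be the first such point in a fixed order. If there is none by time $n$, set $j=n$ and $x=0$. Put $m=j+\lceil L_0\rceil$. When such a point exists, \eqref{lyap1} gives $\E_j\Lambda_m(x)\le CL_0^2=C(\log n)^{5/3}$. Markov's inequality finishes the proof.
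\end{proof}

\section{The exact second order of the cover time}

We can now prove the main result.

\begin{theorem}\label{main}
Let $d\ge2$ and $H=1/d$. Let $g=d(2\pi)^{-d/2}$ and let $\gamma_d$ be given by \eqref{gamma}. There is a finite constant $C$ such that
\[
\lim_{\eps\to0}\P\bigg\{\Big|\frac{\mathcal C_\eps}{g\log(1/\eps)}-d\log\frac1\eps+(1+\gamma_d)\log\log\frac1\eps\Big|\le C\Big(\log\log\frac1\eps\Big)^{9/10}\bigg\}=1 .
\]
\end{theorem}

\begin{remark}
For $d=2$ we have $g=1/\pi$ and $\gamma_2=0$, in agreement with \cite{BK}. For $d\ge3$, the function $r^{2H}$ is strictly subadditive, so $\rho<0$ and $\gamma_d>0$. We have not tried to optimize the exponent $9/10$, and we do not prove tightness or a limit law.
\end{remark}

\begin{proof}[Proof of Theorem \ref{main}]
Let $U^\pm=U_n\pm(\log n)^{9/10}$ and $T^\pm=g(U^\pm)^2/2$. Then
\[
T^\pm=gn\big(dn-(1+\gamma_d)\log n+O((\log n)^{9/10})\big).
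\]
Since $\mathcal C_\eps$ is monotone in $\eps$, it suffices to prove that, as $n\to\infty$,
\begin{align}
\P\{\mathcal C_{\eps_n}\ge T^-\}&\to1,\qquad\text{where }\eps_n=\exp\big(-n-4(\log n)^{9/10}\big),\label{LB}\\
\P\{\mathcal C_{2e^{-n}}\le T^+\}&\to1.\label{UB}
\end{align}

Take $\mathbb L=\Z^d$, $T=T^\pm$ and the original curve $X_0$. The derivative $X_0'$ is a continuous stationary Gaussian process, so $\E\Lambda_0(0)\le CT$. By Poisson summation,
\[
\ell_0(x)-T=\sum_{\xi\in\Z^d\setminus\{0\}}e^{-2\pi^2v|\xi|^2}\int_0^Te^{2\pi i\xi\cdot(X_0(t)-x)}dt .
\]
The coordinates of $X_0(t)-X_0(s)$ have variance at least $|t-s|^{2H}-2v$, so each integral has second moment at most $CT$. Thus $\E\sup_x|\ell_0(x)-T|\le Cn$. With probability tending to one, we therefore have
\begin{equation}\label{init}
\Lambda_0(0)\le n^3,\qquad\sup_x|u_0(x)-U^\pm|\le L_0 .
\end{equation}
We condition on such a curve $X_0$, so that Assumption \ref{ass} applies.

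We begin with \eqref{LB}. By \eqref{init}, the hypothesis of Lemma \ref{descent} on $u_0$ holds up to an additive error $L_0$. This only changes $2L_0$ into $3L_0$ in the last display of its proof, so the lemma applies.

Fix a large $n_*$, and let $n_0=n$ and $n_{i+1}=\lceil(\log n_i)^{9/10}\rceil$. After a successful application of Lemma \ref{descent} with parameter $n_i$, restart at the pair $(m,x)$ that it provides. In the new setting $\Lambda_0(0)\le n_{i+1}^{35/18}$, and hence $u_0\le Cn_{i+1}^{35/36}$ on $[0,1]^d$ by \eqref{lyap2}. So the lemma applies again with parameter $n_{i+1}$, provided $n_{i+1}\ge n_*$. We stop when $n_{i+1}<n_*$.

The total probability of failure is at most $\sum_{i:n_i\ge n_*}C(\log n_i)^{-1/12}\le C(\log n_*)^{-1/12}$. On success we have reached a stopping time $m\le n+3(\log n)^{9/10}$ and a point $x$ with $\Lambda_m(x)\le n_*^2$. Restart there and apply Lemma \ref{hit}(ii) with $\delta=\exp(-(\log n)^{9/10})$. With conditional probability at least $1-Cn_*^2\kappa(\delta)$, some point of the torus is farther than $\delta e^{-m}\ge\eps_n$ from $X([0,T^-])$. Letting $n\to\infty$ and then $n_*\to\infty$ proves \eqref{LB}.

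It remains to prove \eqref{UB}. Write $U=U^+$ and take $R=\infty$. For fixed $x\in[0,1]^d$, let $\lambda^*$ be the least $\lambda\in\{2^i\lambda_0:i\ge0\}$ for which $G_\lambda$ occurs. By Proposition \ref{path},
\begin{equation}\label{lam}
\tP\{\lambda^*>2^i\lambda_0\}\le\exp(-2^i\lambda_0),\qquad i\ge0 .
\end{equation}
Let $f(r)=U-ar-C_1\log n$, where $C_1\ge1$ will be chosen below.

Suppose that $m\le n$ is an integer, that $u_j\ge f(j)$ for all integers $j<m$, and that $f(m)\ge-K$ with $K\ge0$. We claim that
\begin{equation}\label{crude}
B_m\le u_m-U+C\log n+CK+C\sqrt{\lambda^*\big((\lambda^*)^{4/5}+K\big)},
\end{equation}
with $C$ independent of $C_1$. Indeed, let $L=(\lambda^*)^{4/5}$ and $m'=(m-\lceil2L+K\rceil)_+$. If $m'>0$, then $u\ge L$ on $[0,m']$ by Proposition \ref{path}(i). So \eqref{crude} follows by using part (iii) on $[0,m']$ and part (i) on $[m',m]$.

\emph{The barrier.} Let $\mathcal H$ be the event that $u_j(x)\ge f(j)$ for all $x$ and all integers $0\le j\le n$. For $m\le n$, splitting according to whether $|\om(0)|\le n$ gives $|\nabla\ell_m|\le Cne^m(1+\ell_m)$. Suppose that $\mathcal H$ first fails at $j=m$. Then $m\ge1$ and $f(m)>0$, and by the gradient bound the event
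\[
E_m=\{u_j\ge f(j)\text{ for }j<m,\ u_m\le f(m)+1\}
\]
occurs at some point of a fixed $n^{-4}e^{-m}$-net. By \eqref{crude} with $K=0$ and by \eqref{lam},
\[
\P(E_m)=\tE[e^{aB_m+dm};E_m]\le e^{-dm}n^{C-aC_1}\,\tE\, e^{C(\lambda^*)^{9/10}}\le e^{-dm}n^{C+1-aC_1}.
\]
The net has at most $Cn^{4d}e^{dm}$ points. So we can fix $C_1$ such that $\P(\mathcal H)\to1$.

\emph{Missing a ball.} Fix $x$, and let $\mathcal M$ be the event that $X([0,T^+])$ stays farther than $e^{-n}$ from $x$ on the torus. Let $\tau$ be the first integer $j\le n$ with $u_j\le2L_0$, or $\tau=n$ if there is none. Put
\[
E=\{u_j\ge f(j)\text{ for }j\le\tau\},\qquad \Psi=\exp\big(-c(u_\tau-2L_0)_+^2\big)\le e^{CL_0-(a+2)u_\tau}.
\]
Since $\Psi=1$ when $\tau<n$, Lemma \ref{hit}(i) gives
\begin{equation}\label{miss}
\P(\mathcal M\cap\mathcal H)\le\E[\Psi;E]\le e^{dn}\,\tE[e^{aB_\tau}\Psi;E].
\end{equation}

On $E$, the bound \eqref{crude} applies with $m=\tau$ and $K=C\log n$. For large $n$ it gives $e^{aB_\tau}\Psi\le e^{-aU+\lambda^*/8}$. By \eqref{lam}, the event $\{\lambda^*>\lambda_0\}$ contributes at most $e^{-aU-\lambda_0/2}$ to the last expectation in \eqref{miss}.

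Now suppose that $\lambda^*=\lambda_0$. Then $u\ge L_0$ on $[0,\tau]$, so Proposition \ref{path}(iii) holds on this whole interval. In particular,
\[
e^{aB_\tau}\Psi\le e^{-aU+CL_0}\,n^{1/2-\gamma_d}\,e^{-u_\tau}.
\]
If $u_\tau>2\log n$, the last factor is at most $n^{-2}$. Suppose instead that $u_\tau\le2\log n$ and that $E$ occurs. Then $f(\tau)\le2\log n$, so $\tau\ge n-C\log n$. Part (iii) also gives $\widetilde B_r=u_r-f(r)+O(\log n)$ on $[0,\tau]$. Using part (i) between integer times and on $[\tau,n]$, we conclude that
\[
\min_{0\le r\le n}\widetilde B_r\ge-\lambda_0\qquad\text{and}\qquad\widetilde B_n\le\lambda_0 .
\]
By the reflection principle, this event has $\tP$-probability at most $C\lambda_0^3n^{-3/2}$.

Finally, $aU=2dn-(1+\gamma_d)\log n+a(\log n)^{9/10}$. Inserting the above estimates in \eqref{miss}, we find that for large $n$,
\[
\P(\mathcal M\cap\mathcal H)\le e^{dn-aU+CL_0}\,n^{-1-\gamma_d}\le\exp\big(-dn-(\log n)^{9/10}\big).
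\]
A union bound over an $e^{-n}$-net of the torus gives \eqref{UB}, and Theorem \ref{main} follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BK} D. Belius and N. Kistler, The subleading order of two dimensional cover times. \emph{Probab. Theory Related Fields} 167 (2017).
\bibitem{BRZ} D. Belius, J. Rosen and O. Zeitouni, Tightness for the cover time of the two dimensional sphere. \emph{Probab. Theory Related Fields} 176 (2020).
\bibitem{Br} M. Bramson, Maximal displacement of branching Brownian motion. \emph{Comm. Pure Appl. Math.} 31 (1978).
\bibitem{DMX} R. C. Dalang, C. Mueller and Y. Xiao, Polarity of points for Gaussian random fields. \emph{Ann. Probab.} 45 (2017).
\bibitem{DDG} F. David, B. Duplantier and E. Guitter, Renormalization theory for interacting crumpled manifolds. \emph{Nuclear Phys. B} 394 (1993).
\bibitem{DPRZ} A. Dembo, Y. Peres, J. Rosen and O. Zeitouni, Cover times for Brownian motion and random walks in two dimensions. \emph{Ann. of Math.} 160 (2004).
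\bibitem{DRZ} A. Dembo, J. Rosen and O. Zeitouni, Limit law for Brownian cover time of the two dimensional torus. arXiv:2610.03555.
\bibitem{DRSV} B. Duplantier, R. Rhodes, S. Sheffield and V. Vargas, Critical Gaussian multiplicative chaos: convergence of the derivative martingale. \emph{Ann. Probab.} 42 (2014).
\bibitem{HLX} Y. Hakiki, C. Y. Lee and Y. Xiao, Polarity of points for Gaussian random fields in critical dimension. arXiv:2604.08129.
\bibitem{HMT} M. Huesmann, F. Mattesini and D. Trevisan, Wasserstein asymptotics for the empirical measure of fractional Brownian motion on a flat torus. arXiv:2205.01025.
\bibitem{LX} C. Y. Lee and Y. Xiao, Chung-type law of the iterated logarithm and exact moduli of continuity for a class of anisotropic Gaussian random fields. \emph{Bernoulli} 29 (2023).
\bibitem{NV} S. V. Nagaev and V. I. Vakhtel, Limit theorems for probabilities of large deviations of a Galton--Watson process. \emph{Discrete Math. Appl.} 13 (2003).
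\bibitem{PSV} G. C. Papanicolaou, D. Stroock and S. R. S. Varadhan, Martingale approach to some limit theorems. In \emph{Papers from the Duke Turbulence Conference}, Duke Univ., 1977.
\bibitem{T95} M. Talagrand, Hausdorff measure of trajectories of multiparameter fractional Brownian motion. \emph{Ann. Probab.} 23 (1995).
\bibitem{T98} M. Talagrand, Multiple points of trajectories of multiparameter fractional Brownian motion. \emph{Probab. Theory Related Fields} 112 (1998).
\bibitem{Z} Y. Zhou, A limit law for the cover time of the two-dimensional discrete torus. arXiv:2610.01852.
\end{thebibliography}

\end{document}
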